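\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\cali}{\mathcal{I}}
\newcommand{\calj}{\mathcal{J}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ep}{\varepsilon}

\title[Basepoint-freeness thresholds and basis type divisors]
{Basepoint-freeness thresholds and basis type divisors on abelian varieties}
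\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A.~Ito bounded the basepoint-freeness threshold of a polarized abelian threefold
in terms of the degrees of its abelian subvarieties,
answering a question of F.~Caucci in dimension three.

We give a short proof of this theorem by means of a translation invariant version of the stability threshold.
The proof needs no cutting down of log canonical centers and no case analysis.
It works in every dimension, and so answers Caucci's question in general.
\end{abstract}

\maketitle

\section{Introduction}

All varieties are defined over $\C$.
The \emph{basepoint-freeness threshold} $\beta(l)$ of a polarized abelian variety $(X,l)$,
due to Z.~Jiang and G.~Pareschi \cite{JP20}, controls the line bundles $L$ in the class $l$ in two ways:
\begin{enumerate}
\item $L$ is basepoint free exactly when $\beta(l)<1$ \cite[Section 8]{JP20}.
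\item For an integer $p\geq 0$, $L$ has property $(N_p)$ as soon as $\beta(l)<1/(p+2)$ \cite[Theorem 1.1]{Cau20}.
\end{enumerate}
This makes numerical upper bounds for $\beta(l)$ desirable, and F.~Caucci proposed one.

\begin{ques}[\cite{Cau20}]\label{ques}
Let $t>0$ be rational and put $B_t=tl$.
Do the inequalities $(B_t^{\dim Z}.Z)>(\dim Z)^{\dim Z}$, for all nonzero abelian subvarieties $Z\subset X$, force $\beta(l)<t$?
\end{ques}

The answer is yes for surfaces by \cite{Ito18}, \cite{Cau20},
and for threefolds by the main theorem of A.~Ito's paper \cite{Ito22},
which sharpens work of V.~Lozovanu \cite{Loz18}.
Ito's proof separates cases according to the dimension of a minimal log canonical center
and of the abelian subvariety it generates.
It relies on Helmke's method of cutting down centers, Debarre's bound for degrees of curves,
estimates of restricted volumes, and Poincar\'e reducibility.
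In arbitrary dimension, Jiang \cite{Jia22} uses subadjunction and generic vanishing to obtain $\beta(l)<2t$.
He also settles Question~\ref{ques} for very general $(X,l)$,
apart from finitely many primitive polarization types in each dimension \cite{Jia23}.

The purpose of this paper is to give a simpler proof of Ito's theorem.
The dimension plays no role in the argument, so we state the result in general.

\begin{thm}\label{main}
Let $(X,l)$ be a polarized abelian variety, let $t>0$ be rational, and put $B_t=tl$.
If $(B_t^{\dim Z}.Z)>(\dim Z)^{\dim Z}$ for every nonzero abelian subvariety $Z\subset X$, including $Z=X$,
then $\beta(l)<t$.
\end{thm}

For $\dim X=3$ the hypothesis reads $(B_t^3)>27$, $(B_t^2.S)>4$ and $(B_t.C)>1$
for all abelian surfaces $S$ and elliptic curves $C$ in $X$, and we recover \cite[Theorem 1.2]{Ito22}.
To our knowledge the theorem is new for $\dim X\geq 4$.
Together with (1) and (2), it gives at once the following corollary, which answers \cite[Question 4.2]{Ito18}.

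\begin{cor}
Let $L$ be an ample line bundle on an abelian variety $X$, and let $p\geq -1$ be an integer such that
$(L^{\dim Z}.Z)>((p+2)\dim Z)^{\dim Z}$ for every nonzero abelian subvariety $Z\subset X$.
Then $L$ is basepoint free, and it has property $(N_p)$ if $p\geq 0$.
\end{cor}

Theorem~\ref{main} follows by Nadel vanishing from the next result.
A statement of this kind was conjectured by Lozovanu \cite[Conjecture 7.2]{Loz18}; see also \cite[Question 6.3]{Ito22}.

\begin{thm}\label{center}
Let $B$ be an ample $\Q$-divisor on an abelian variety $X$ of dimension $g\geq1$, with $(B^g)>g^g$.
Then there are an effective $\Q$-divisor $F$ and an abelian subvariety $Y\subsetneq X$, possibly a point,
such that $B-F$ is ample and $\calj(X,F)=\cali_Y$.
\end{thm}

To find $Y$, we minimize a translation invariant function on the set of divisors over $X$.
Any two minimizers turn out to be log canonical places of a single pair.
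As a result, a smallest center of a minimizer coincides with each of its translates that it meets,
so it is a translate of an abelian subvariety.

The tools come from K-stability.
Our function is a variant of the one defining the stability threshold of Fujita--Odaka \cite{FO18} and Blum--Jonsson \cite{BJ20}.
The closest antecedent is the work of Z.~Zhuang \cite[Section 3]{Zhu21},
who uses bases compatible with two valuations, as in Abban--Zhuang \cite{AZ22},
to intersect the centers of minimizers on log Fano pairs.
The constant $g^g$ comes from removing an ample component from a basis type divisor,
a device we take from \cite{AZ22} and Liu--Xu--Zhuang \cite[Section 3]{LXZ22}.
A different minimization over bases and valuations underlies the recent proof of Fujita's freeness conjecture in \cite{OAI26}.
What we add is a minimum over a whole numerical class of line bundles,
which makes the function translation invariant in each fixed degree,
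and the comparison of a minimizer with its translates.
No result of these papers, or of \cite{Ito22}, is assumed in the proofs.

Section~\ref{sec_prelim} collects definitions and standard facts.
In Section~\ref{sec_threshold} we introduce the function and study its minimizers.
Section~\ref{sec_proof} contains the proofs of the two theorems.

\section{Preliminaries}\label{sec_prelim}

From now on, $X$ is an abelian variety of dimension $g$ with origin $o$.

\subsection{Basepoint-freeness threshold}
We write $\tau_x$ for the translation by $x\in X$, $\mu_b$ for the multiplication by an integer $b>0$,
and $X[b]$ for the kernel of $\mu_b$.
Numerical equivalence is denoted by $\equiv$; for line bundles on $X$ it is congruence modulo $\Pic^0(X)$.
We have $\mu_b^*M\equiv M^{b^2}$ for every line bundle $M$.
If $M$ is ample, then $h^0(M)=(M^g)/g!$, $h^1(M)=0$,
and every line bundle numerically equivalent to $M$ is a translate of $M$ (see \cite[\S\S 8, 16]{Mum70}).

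\begin{defn}[{\cite[Section 8]{JP20}}]\label{def_beta}
For a polarization $l$, the number $\beta(l)$ is the infimum of the fractions $a/b$, with $a,b$ positive integers,
such that $H^1(X,\mu_b^*\cali_o\otimes M)=0$ for a general line bundle $M$ in the class $ab\,l$.
\end{defn}

We say that $M$ \emph{separates} a finite set $\Sigma\subset X$ if $H^0(X,M)\to H^0(\Sigma,M|_\Sigma)$ is surjective.
Since $\mu_b^*\cali_o=\cali_{X[b]}$ and $h^1(M)=0$,
the vanishing in Definition~\ref{def_beta} means that $M$ separates $X[b]$.

\subsection{Singularities of pairs}
A \emph{divisor over $X$} is a prime divisor $E$ on a smooth projective variety $X'$
with a birational morphism $f\colon X'\to X$; we identify it with its valuation $\ord_E$.
Its \emph{center} is $f(E)$, and its \emph{log discrepancy} is $A(E)=1+\ord_E K_{X'/X}$.

Let $\Delta$ be an effective $\Q$-divisor.
The pair $(X,\Delta)$ is \emph{log canonical} (\emph{lc}) if $\ord_E\Delta\leq A(E)$ for all $E$ over $X$.
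The divisors for which equality holds are then its \emph{lc places}.
Their centers, which are finite in number, are its \emph{lc centers}.
The \emph{multiplier ideal} $\calj(X,\Delta)$ consists of the local functions $\varphi$ such that
\begin{equation}\label{eq_J}
\ord_E\varphi+A(E)-\ord_E\Delta>0
\end{equation}
for all prime divisors $E$ on a fixed log resolution of $\Delta$.
For a nonzero ideal $\fa\subset\calo_X$ we put $\lct(\fa)=\inf_E A(E)/\ord_E\fa$,
where a quotient with denominator zero is $+\infty$.
This infimum is attained on any log resolution of $\fa$.

We quote two classical results.

\begin{thm}\label{classical}
Let $\Delta$ be an effective $\Q$-divisor on $X$.
\begin{enumerate}
\item \textup{(\cite[Proposition 1.5]{Kaw97})}
If $(X,\Delta)$ is lc and $Z_1,Z_2$ are lc centers, then so are the irreducible components of $Z_1\cap Z_2$.
\item \textup{(Nadel vanishing, \cite[Theorem 9.4.8]{Laz04})}
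If $M$ is a line bundle and $M-\Delta$ is ample, then $H^1(X,M\otimes\calj(X,\Delta))=0$.
\end{enumerate}
\end{thm}

The next two lemmas are standard as well. We include proofs in the form we need.

\begin{lem}\label{ideals}
Fix a line bundle $R$, and consider the nonzero ideals $\fa\subset\calo_X$ such that $R\otimes\fa$ is globally generated.
\begin{enumerate}
\item On these ideals, $\lct(\fa)$ takes only finitely many values.
\item Let $D\in|R|$ be the divisor of a general section of $R\otimes\fa$,
and let $c\in(0,1)$ be rational with $c\leq\lct(\fa)$.
Then $(X,cD)$ is lc, and each of its lc places $G$ satisfies $A(G)=c\ord_G\fa$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) These ideals are the base ideals of the nonzero subspaces of $H^0(R)$,
so they form a family over a finite union of Grassmannians.
Over any subvariety $T$ of the base, take a log resolution of the family.
By generic smoothness, it restricts to log resolutions with the same coefficients over a dense open subset of $T$,
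where $\lct$ is therefore constant. We conclude by noetherian induction.

(2) Let $f\colon X'\to X$ be a log resolution of $\fa$, with $\fa\calo_{X'}=\calo_{X'}(-\Gamma)$.
Then $f^*D=\Gamma+D'$, where $D'$ is a general member of a free linear system.
By Bertini's theorem and $c\leq\lct(\fa)$, the divisor $c\Gamma-K_{X'/X}+D'$
has simple normal crossing support and coefficients at most $1$.
Such a divisor has nonnegative log discrepancies \cite[Corollary 2.31]{KM98}.
Hence, for every $G$ over $X$,
\[
A(G)\geq c\ord_G\fa+\ord_GD'=c\ord_GD+(1-c)\ord_GD'.
\]
So $(X,cD)$ is lc, and an lc place $G$ has $\ord_GD'=0$ and $A(G)=c\ord_G\fa$.
\end{proof}

\begin{lem}[Tie-breaking]\label{tie}
Let $(X,\Delta)$ be lc, and let $Y$ be an lc center that contains no other lc center.
If $B$ is a $\Q$-divisor with $B-\Delta$ ample,
then there is an effective $\Q$-divisor $F$ with $B-F$ ample and $\calj(X,F)=\cali_Y$.
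\end{lem}

\begin{proof}
Choose an effective divisor $T$ containing $Y$ and no other lc center,
and a log resolution $X'$ of $\Delta+T$ on which some lc place with center $Y$ appears.
Put $F=(1-\ep)\Delta+\eta T$ with rational $0<\ep\ll\eta\ll1$, so that $B-F$ is ample.
For a prime divisor $G\subset X'$, the number
\[
A(G)-\ord_GF=(A(G)-\ord_G\Delta)+\ep\ord_G\Delta-\eta\ord_GT
\]
equals $1$ outside a fixed finite set of divisors.
It is positive if $G$ is not an lc place of $(X,\Delta)$.
It is also positive if $G$ is an lc place with center other than $Y$, since then $\ord_GT=0<\ord_G\Delta$.
If $G$ is an lc place with center $Y$, it lies in $(-1,0)$.
Thus the conditions \eqref{eq_J} for $F$ say exactly that $\varphi$ vanishes on $Y$.
\end{proof}

\section{A translation invariant threshold}\label{sec_threshold}

In this section $g\geq2$. We fix a very ample line bundle $L$ on $X$ and an integer $m\geq1$.
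All line bundles $M\equiv L^m$ have $h^0(M)=N$, where $N=m^g(L^g)/g!$.

\begin{defn}
For a line bundle $M\equiv L^m$ and a divisor $E$ over $X$, put
\[
V_E^j(M)=\{s\in H^0(M)\mid \ord_Es\geq j\},\qquad S_M(E)=\sum_{j\geq1}\dim V^j_E(M).
\]
The sum is finite, so $S_M(E)$ is a nonnegative integer. We define
\[
S(E)=\min_{M\equiv L^m}S_M(E),\qquad \delta=\inf_E\frac{A(E)}{S(E)},
\]
and we call $E$ a \emph{minimizer} if it attains this infimum.
\end{defn}

Let $E+x$ be the image of $E$ under $\tau_x$.
Then $A(E+x)=A(E)$ and $S_M(E+x)=S_{\tau_x^*M}(E)$.
As $\tau_x^*$ permutes the line bundles $M\equiv L^m$, we get $S(E+x)=S(E)$.
Thus \emph{translates of minimizers are minimizers}. This is the reason for taking the minimum over $M$.

We begin with two dimension counts.

\begin{lem}\label{count}
Let $v=(L^g)^{1/g}$ and let $H\in|L|$ be a prime divisor. As $m\to\infty$,
\[
\frac{S(H)}{mN}\geq\frac1{g+1}+O(1/m),\qquad mN\delta\leq\frac{g+1}{v}+O(1/m).
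\]
\end{lem}

\begin{proof}
For $M\equiv L^m$ and $1\leq j<m$, we have $\dim V^j_H(M)=h^0(M(-jH))=(1-j/m)^gN$.
Summing over $j$ gives the first inequality.

Let $E_o$ be the exceptional divisor of the blow-up of $o$, and let $k=\lfloor mv\rfloor$.
Vanishing to order $j$ at $o$ imposes at most $\binom{j+g-1}{g}$ linear conditions.
Since $N=(mv)^g/g!$, we obtain
\[
S(E_o)\geq\sum_{j=1}^k\left(N-\binom{j+g-1}{g}\right)=kN-\binom{k+g}{g+1}
=mN\left(\frac{gv}{g+1}+O(1/m)\right).
\]
The second inequality follows from $\delta\leq A(E_o)/S(E_o)=g/S(E_o)$.
\end{proof}

In particular $\delta<1$ for large $m$. The next proposition is the main step.

\begin{prop}\label{key}
Assume $\delta<1$.
\begin{enumerate}
\item A minimizer exists. In particular, $\delta$ is a positive rational number.
\item For any two divisors $E_1,E_2$ over $X$, there is $D\in|L^{mN+1}|$ such that
$\ord_{E_i}D\geq S(E_i)$ for $i=1,2$, the pair $(X,\delta D)$ is lc, and all its lc places are minimizers.
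If $E_i$ is a minimizer, then it is an lc place of $(X,\delta D)$.
\end{enumerate}
\end{prop}

\begin{proof}
We first attach an ideal to any two divisors $E_1,E_2$ over $X$.
For each $M\equiv L^m$, choose a basis $s_1,\dots,s_N$ of $H^0(M)$ such that each of the subspaces
$U^i=V^i_{E_1}(M)$ and $W^j=V^j_{E_2}(M)$ is spanned by a subset of it (cf.\ \cite[Lemma 3.1]{AZ22}).
To get one, lift a basis of each quotient
\[
(U^i\cap W^j)/(U^{i+1}\cap W^j+U^i\cap W^{j+1}),\qquad i,j\geq0.
\]
This works because these quotients are the graded pieces of the filtrations induced by $W^\bullet$ on the $U^i/U^{i+1}$,
and also of those induced by $U^\bullet$ on the $W^j/W^{j+1}$.

Let $D_M=\sum_{k}\operatorname{div}(s_k)$ be the associated \emph{basis type divisor}.
For every $G$ over $X$,
\[
\ord_GD_M=\sum_{j\geq1}\#\{k\mid s_k\in V^j_G(M)\}\leq S_M(G),
\]
with equality for $G=E_1,E_2$. Now put
\[
\fa=\fa(E_1,E_2)=\sum_{M\equiv L^m}\calo_X(-D_M)\subset\calo_X.
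\]
This is a coherent ideal because $X$ is noetherian, and $\ord_G\fa=\min_M\ord_GD_M$. Hence
\begin{equation}\label{eq_a}
\ord_G\fa\leq S(G)\ \text{ for all $G$ over $X$},\qquad \ord_{E_i}\fa=S(E_i)\ \text{ for } i=1,2.
\end{equation}
Each line bundle $L^{mN+1}(-D_M)$ is numerically equivalent to $L$,
so it is a translate of $L$ and is globally generated.
Therefore their sum $L^{mN+1}\otimes\fa$ is globally generated. Moreover, \eqref{eq_a} gives
\begin{equation}\label{eq_lct}
\delta\leq\lct(\fa)\leq A(E_1)/S(E_1).
\end{equation}

(1) By \eqref{eq_lct}, $\delta$ is the infimum of $\lct(\fa(E_1,E_2))$ over all $E_1,E_2$.
By Lemma~\ref{ideals}~(1), it equals $\lct(\fa)$ for one of these ideals.
If $G$ computes $\lct(\fa)$, then $\delta=A(G)/\ord_G\fa\geq A(G)/S(G)$, so $G$ is a minimizer.

(2) Let $D$ be the divisor of a general section of $L^{mN+1}\otimes\fa$, where $\fa=\fa(E_1,E_2)$.
Then $\ord_{E_i}D\geq S(E_i)$ by \eqref{eq_a}.
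By \eqref{eq_lct} and Lemma~\ref{ideals}~(2), the pair $(X,\delta D)$ is lc,
and each lc place $G$ satisfies $A(G)=\delta\ord_G\fa\leq\delta S(G)$, so it is a minimizer.
Finally, if $E_i$ is a minimizer, then $\delta\ord_{E_i}D\geq\delta S(E_i)=A(E_i)$, so $E_i$ is an lc place.
\end{proof}

\begin{cor}\label{abelian}
Assume $\delta<1$. Let $E$ be a minimizer whose center $Y$ has the least dimension among the centers of minimizers.
If $o\in Y$, then $Y$ is an abelian subvariety.
\end{cor}

\begin{proof}
Let $y\in Y$. Proposition~\ref{key}~(2), applied to the minimizers $E$ and $E+y$,
gives an lc pair $(X,\delta D)$ having $Y$ and $Y+y$ as lc centers. Both contain $y$.
By Theorem~\ref{classical}~(1), an irreducible component of $Y\cap(Y+y)$ is an lc center of this pair,
and hence the center of a minimizer.
Its dimension is therefore at least $\dim Y$, which forces $Y+y=Y$.
So $Y-y=Y$ for all $y\in Y$, and the irreducible closed subset $Y$ is a subgroup of $X$.
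\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{center}}\label{sec_proof}

\begin{proof}[Proof of Theorem~\ref{center}]
For $g=1$, the divisor $F=o$ works. Let $g\geq2$.
Write $B\equiv rL$ with $L$ very ample and $r\in\Q_{>0}$.
With $v=(L^g)^{1/g}$, the hypothesis says that $g/v<r$.
Fix a prime divisor $H\in|L|$ with $o\notin H$.
By Lemma~\ref{count},
\[
c:=\delta\,(mN+1-S(H))\leq\frac{g+1}{v}\cdot\frac{g}{g+1}+O(1/m)=\frac gv+O(1/m).
\]
So we can fix $m$ such that $\delta<1$ and $c<r$.

Choose a minimizer $E$ whose center $Y\subsetneq X$ has the least dimension,
and translate it so that $o\in Y$.
Then $Y$ is an abelian subvariety by Corollary~\ref{abelian}.
Let $D$ be given by Proposition~\ref{key}~(2) for $E_1=E$ and $E_2=H$, and put
\[
\Delta=\delta\,(D-S(H)H)\equiv cL.
\]
Then $B-\Delta$ is ample, and $0\leq\Delta\leq\delta D$ because $\ord_HD\geq S(H)$.
Hence $(X,\Delta)$ is lc, and its lc places are lc places of $(X,\delta D)$, so they are minimizers.
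Since $o\notin H$, we have $\ord_EH=0$, and $E$ remains an lc place of $(X,\Delta)$.
Thus $Y$ is an lc center of $(X,\Delta)$ of least dimension, and Lemma~\ref{tie} provides $F$.
\end{proof}

The last step is the vanishing argument of \cite{LPP11} and \cite{Cau20},
combined with induction on abelian subvarieties as in \cite[Section 6 and Remark 8.3]{Ito22} and \cite[Section 2]{Jia22}.

\begin{proof}[Proof of Theorem~\ref{main}]
Write $t=a/b$ with positive integers $a,b$.
We show by induction on $g=\dim X$ that, under the hypothesis of the theorem,
every line bundle $M$ in the class $ab\,l$ separates $X[b]$.
This is trivial for $g=0$.

Let $g\geq1$, and take $F$ and $Y$ from Theorem~\ref{center} for $B\equiv tl$.
Since $\mu_b(Y)=Y$, the preimage $W=\mu_b^{-1}(Y)$ equals $Y+X[b]$.
Thus, for suitable $p_1,\dots,p_n\in X[b]$,
\[
W=\bigsqcup_{i=1}^n\,(Y+p_i),\qquad X[b]=\bigsqcup_{i=1}^n\,(Y[b]+p_i).
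\]
As $\mu_b$ is \'etale, a log resolution of $F$ pulls back to one of $\mu_b^*F$,
and $\calj(X,\mu_b^*F)=\mu_b^*\cali_Y=\cali_W$.
The class $M-\mu_b^*F\equiv b^2(tl-F)$ is ample.
By Theorem~\ref{classical}~(2), the restriction map
\[
H^0(X,M)\longrightarrow H^0(W,M|_W)=\bigoplus_{i=1}^n H^0(Y+p_i,M|_{Y+p_i})
\]
is surjective.
Now $(Y,l|_Y)$ satisfies the hypothesis of the theorem, $\dim Y<g$,
and $(\tau_{p_i}^*M)|_Y$ lies in the class $ab\,l|_Y$.
By induction $(\tau_{p_i}^*M)|_Y$ separates $Y[b]$; that is, $M|_{Y+p_i}$ separates $Y[b]+p_i$.
Hence $M$ separates $X[b]$. This completes the induction and shows that $\beta(l)\leq t$.

It remains to make the inequality strict.
For each dimension $d\geq1$ of an abelian subvariety of $X$,
the positive integers $(l^d.Z)$ with $Z$ abelian of dimension $d$ have a minimum.
So the hypothesis amounts to at most $g$ strict inequalities on $t$,
and it still holds for some rational $t'$ with $0<t'<t$.
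Applying the above to $t'$ gives $\beta(l)\leq t'<t$.
\end{proof}

\end{document}
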